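\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\spn}{span}

\title{Min Sum Ordering with Cut Costs:\\
An $O(\sqrt{\log n})$-Approximation for Linear Arrangement\\
and a Constant Factor for Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study min sum ordering problems in which the cost of an initial set is the weight of the edges, or hyperedges, that leave it. This cost is not monotone. The family includes Minimum Linear Arrangement and Minimum Containing Interval Graph. Suppose we are given a metric in which every set of $m$ elements has two subsets of size $\Omega(m)$ at distance at least $m/\alpha$. We show that the metric can be rounded to an ordering whose cost is $O(\alpha)$ times the total weighted length of the edges. Earlier rounding methods lose a further factor of $\log\log n$. As a result, both problems have an $O(\sqrt{\log n})$-approximation, which matches the best ratio known for Sparsest Cut. Both also have a constant-factor approximation on planar graphs, and on every class of graphs that excludes a fixed minor. The best previous ratios were $O(\sqrt{\log n}\log\log n)$, from 2006, and $O(\log\log n)$ for planar graphs, from 1998.
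\end{abstract}

\section{Introduction}
\label{sec:intro}

In many problems of scheduling, search and testing, the elements of a finite set are put in order and a charge is made for every initial set of the order. \cite{HHL20} gave a common treatment of such problems when the cost of a set is non-decreasing and subadditive. Extending an argument of \cite{FLT04}, they showed that an $\alpha$-approximation for finding one set of maximum density gives a $4\alpha$-approximation for the ordering problem. For these costs, choosing a whole ordering is no harder, up to a constant, than choosing one good set.

This paper asks whether the same is true of the best known costs that are not monotone, namely cut functions. In \emph{Minimum Linear Arrangement} (MLA), the $n$ vertices of an edge-weighted graph are placed at the points $1,\ldots,n$ so as to minimize the total weighted length of the edges. This total is the sum, over all initial sets, of the weight of the edges leaving the set. Thus MLA is a min sum ordering problem, as \cite{ITT12} emphasized. The corresponding problem for one set is to find a sparse or balanced cut. That can be done within a factor $O(\sqrt{\log n})$ in general \citep{ARV09} and within a constant factor in planar graphs \citep{KPR93}. In both cases, the best ratio known for MLA has been larger by a factor of $\log\log n$. We remove this factor.

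We work with the following problem. Let $H=(V,E)$ be a hypergraph with weights $w_e\ge 0$, and let $P\subseteq V$ be a set of $n$ \emph{marked} elements. We refer to hyperedges simply as edges. For $S\subseteq V$, let $f(S)$ be the total weight of the edges that meet both $S$ and $V\setminus S$, and let $g(S)=|S\cap P|$. For a permutation $\pi$ of $V$, let $S^\pi_j$ be the set of its first $j$ elements. The \emph{Min Sum Cut Ordering} problem (MSCO) is to minimize
\begin{equation}\label{eq:obj}
C(\pi)=\sum_{j=1}^{|V|} f(S^\pi_j)\bigl(g(S^\pi_j)-g(S^\pi_{j-1})\bigr)
      =\sum_{e\in E} w_e \spn_\pi(e).
\end{equation}
Here $\spn_\pi(e)$ is the number of marked elements from the first element of $e$ up to, but not including, its last element. The first sum is the objective of the Min Sum Permutation Problem of \cite{HHL20}. MLA is the case in which $H$ is a graph and $P=V$. Hyperedges and unmarked elements will let us treat Minimum Containing Interval Graph as well.

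All the best algorithms for these problems first compute a metric by solving a relaxation. By a \emph{metric} we mean a symmetric, non-negative, rational function $d$ on $V\times V$ that vanishes on the diagonal and satisfies the triangle inequality. Distinct elements may be at distance zero. Write $d(e)$ for the largest distance between two elements of $e$, and $d(A,B)$ for the smallest distance between an element of $A$ and an element of $B$. The \emph{volume} of a set $S\subseteq V$ is
\[
W(S)=\sum_{e\in E:\ e\subseteq S} w_e\, d(e).
\]
Let $\alpha\ge1$ and $0<\beta\le 1/2$ be rational. We call $d$ \emph{$(\alpha,\beta)$-separable} if every $U\subseteq P$ with $|U|\ge2$ has subsets $A$ and $B$ with
\[
|A|,\,|B|\ge\beta|U| \qquad\text{and}\qquad d(A,B)\ge |U|/\alpha .
\]
We call $(A,B)$ a \emph{separated pair} for $U$. This is the usual property from which one good balanced cut is obtained. Our main result says that it also gives a good ordering.

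\begin{theorem}\label{thm:main}
There is an absolute constant $c_0$ such that, for every $(\alpha,\beta)$-separable metric, some permutation $\pi$ satisfies
\[
C(\pi)\le \frac{c_0}{\beta}\,\alpha\, W(V).
\]
Given a procedure that returns separated pairs, such a permutation can be found in polynomial time.
\end{theorem}

Applying Theorem~\ref{thm:main} to the standard relaxations gives the following.

\begin{theorem}\label{thm:apps}
Minimum Linear Arrangement and Minimum Containing Interval Graph have randomized polynomial time approximation algorithms with ratio
\begin{enumerate}
\item[(i)] $O(\sqrt{\log n})$ on all graphs with $n$ vertices, and
\item[(ii)] $O(h)$ on graphs with no $K_h$ minor, and so $O(1)$ on planar graphs.
\end{enumerate}
\end{theorem}

Part (i) improves the ratio $O(\sqrt{\log n}\log\log n)$ of \cite{CHKR10}, which \cite{FL07} obtained independently for MLA. Part (ii) improves the ratio $O(\log\log n)$ of \cite{RR04}. To our knowledge these were the best previous bounds, and no constant factor was known for planar graphs. We also determine, up to a constant, the integrality gap of the standard linear program for MLA on graphs with no $K_h$ minor.

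The proof of Theorem~\ref{thm:main} builds on the method of \cite{RR04}. They sweep across the metric, cut the graph at many levels at once, and pay for the cuts with the volume of the edges that are deleted. For this to work, the chosen cuts must have similar weights. The levels are therefore sorted into classes by weight, and only one class is used. The extra factor $\log\log n$ is the number of classes that have to be considered.

Our algorithm is also paid by edges that it does not delete. Each subproblem carries two distant subsets, and the minimum cut between them defines a \emph{credit}, which never exceeds the volume of the subproblem. If the subsets are far apart compared with the size of the subproblem, we sweep between them. The sweep either deletes enough volume or exposes new distant subsets with a much larger minimum cut. If the subsets are close, we either replace them by a separated pair with more credit, or find a balanced cut too light to damage the credit. In the last case the subproblems shrink, which makes the credit worth more. In every case, the cost of a step is covered by deleted volume or by growth of the credit.

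Theorem~\ref{thm:main} differs from the theorem of \cite{HHL20} in two respects. It needs a separable metric, and does not accept an arbitrary algorithm for Sparsest Cut. Its constant is also large: our proof gives $c_0<1.05\cdot10^6$, and we have not tried to reduce it. For general submodular costs given by an oracle, which we do not treat, see \cite{ITT12} and \cite{AS26}.

We prove Theorem~\ref{thm:main} in Section~\ref{sec:main}, using nothing beyond minimum cut computations. In Section~\ref{sec:special} we apply it to linear arrangement in general graphs and in graphs with an excluded minor. Section~\ref{sec:interval} treats interval graphs, and Section~\ref{sec:future} lists some open problems.

\section{Approximating MSCO}
\label{sec:main}

Fix an $(\alpha,\beta)$-separable metric $d$. In Subsection~\ref{sec:credit} we define the credit. In Subsection~\ref{sec:divide} we give two ways of dividing a subproblem, and in Subsection~\ref{sec:proof} we combine them.

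\subsection{Pairs, Credit and Chains}
\label{sec:credit}

For $X\subseteq S\subseteq V$, let $\delta_S(X)$ be the total weight of the edges $e\subseteq S$ that meet both $X$ and $S\setminus X$. We say that $X$ \emph{cuts} these edges. For disjoint $A,B\subseteq S$, let
\[
\kappa_S(A,B)=\min\{\delta_S(X): A\subseteq X\subseteq S\setminus B\}.
\]
A minimizer can be found by one maximum flow computation \citep{Law73}. The value is zero if $A$ or $B$ is empty.

For $\ell>0$ and $m\ge0$, define
\[
\varphi(\ell,m)=\frac{\ell^2}{\ell+m/\alpha}.
\]
This function is increasing in $\ell$ and decreasing in $m$, and $\varphi(\ell,m)\le\varphi(\ell,0)=\ell$. We will also use
\begin{equation}\label{eq:phi}
\varphi(\theta\ell,m)\ge\theta^2\varphi(\ell,m)\quad(0<\theta\le1),
\qquad
\sum_j\varphi(\ell_j,m_j)\ge\varphi\Bigl(\sum_j\ell_j,\sum_j m_j\Bigr).
\end{equation}
The first inequality is immediate, and the second is the Cauchy--Schwarz inequality.

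A \emph{pair in $S$} consists of sets $A,B\subseteq S$ such that either one of them is empty or $d(A,B)>0$. Its \emph{credit} is zero in the first case. In the second case it is
\[
\Gamma_S(A,B)=\kappa_S(A,B)\,\varphi\bigl(d(A,B),\,g(S)\bigr).
\]
So the credit is the minimum cut times the distance, discounted when the distance is small compared with $g(S)/\alpha$.

\begin{lemma}\label{lem:credit}
Every pair $(A,B)$ in $S$ satisfies $\Gamma_S(A,B)\le W(S)$.
\end{lemma}

\begin{proof}
We may assume that $A$ and $B$ are non-empty. Let $\ell=d(A,B)$. For $0\le t<\ell$, the set $L_t=\{v\in S: d(v,A)\le t\}$ contains $A$ and avoids $B$. An edge $e$ is cut by $L_t$ for a range of $t$ of length at most $d(e)$. Hence
\[
\Gamma_S(A,B)\le \kappa_S(A,B)\,\ell\le\int_0^\ell\delta_S(L_t)\,dt\le W(S).\qedhere
\]
\end{proof}

The algorithm divides a set $S$ by a \emph{chain} $\emptyset=X_0\subset X_1\subset\cdots\subset X_r=S$. The \emph{parts} of the chain are the sets $S_i=X_i\setminus X_{i-1}$. We allow $r=1$, and then call the chain \emph{trivial}. An edge $e\subseteq S$ is \emph{split} if it is not contained in one part. The \emph{deleted volume} $R$ and the \emph{price} $D$ of the chain are
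\[
R=\sum_{e\text{ split}}w_e\,d(e),
\qquad
D=\sum_{i=1}^r g(S_i)\bigl(\delta_S(X_{i-1})+\delta_S(X_i)\bigr).
\]
Clearly
\begin{equation}\label{eq:volume}
W(S)=R+\sum_{i=1}^r W(S_i).
\end{equation}
For a permutation $\pi$ of $S$, write $C_S(\pi)=\sum_{e\subseteq S}w_e\spn_\pi(e)$.

\begin{lemma}\label{lem:concat}
If $\pi$ is the concatenation of permutations $\pi_1,\ldots,\pi_r$ of $S_1,\ldots,S_r$, then $C_S(\pi)\le D+\sum_i C_{S_i}(\pi_i)$.
\end{lemma}

\begin{proof}
An edge contained in $S_i$ has the same span under $\pi$ as under $\pi_i$. Suppose a marked element of $S_i$ is counted in the span of a split edge $e$. Then $e$ has an element in $X_i$ and an element outside $X_{i-1}$. Since $e\not\subseteq S_i$, it also has an element in $X_{i-1}$ or an element outside $X_i$. So $e$ is cut by $X_{i-1}$ or by $X_i$. The split edges therefore contribute at most $D$.
\end{proof}

\subsection{Sweeping and Bisecting}
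\label{sec:divide}

Throughout, let $K=162$. The first way of dividing a set makes only cuts that are within a factor $K$ of the minimum cut of the current pair.

\begin{lemma}[Sweep]\label{lem:sweep}
Let $(A,B)$ be a pair in $S$ with credit $\Gamma>0$, and let $\omega=\kappa_S(A,B)$. In polynomial time we can find a chain, and a pair in each part $S_i$ with credit $\Gamma_i$, such that
\[
D\le 2K\omega\, g(S)
\qquad\text{and}\qquad
KR+\sum_i\Gamma_i\ge 2\Gamma .
\]
\end{lemma}

\begin{proof}
Let $\ell=d(A,B)$, and let $y(v)=\min\{d(v,A),\ell\}$ for $v\in S$. Then $|y(u)-y(v)|\le d(u,v)$. Let $0=t_0<t_1<\cdots<t_q=\ell$ be the values taken by $y$. We write $\{y\le t\}$ for $\{v\in S:y(v)\le t\}$, and similarly for other conditions.

All intervals $[s,s']$ in the construction have $s<s'$ and endpoints among $t_0,\ldots,t_q$. A set $X$ \emph{lies in} $[s,s']$ if
\[
\{y\le s\}\subseteq X\subseteq\{y<s'\}.
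\]
An interval is \emph{light} if some $X$ lying in it has $\delta_S(X)\le K\omega$, and \emph{heavy} otherwise. One minimum cut computation decides which. An interval that contains a light interval is light.

\medskip
\noindent\textbf{Blocks.}
We cover $[0,\ell]$ by consecutive intervals $I_1,\ldots,I_p$, called blocks, from left to right. Suppose the next block starts at $t_a$. If $[t_a,t_{a+1}]$ is light, it is the next block. Otherwise the next block is the longest heavy interval that starts at $t_a$.

The union of two consecutive blocks is light. This is clear if the first block is light, and follows from its maximality if it is heavy. Choose a residue class modulo $3$ such that the blocks whose index is in this class have total length at least $\ell/3$. Call these blocks \emph{selected}.

\medskip
\noindent\textbf{The chain.}
Besides $\emptyset$ and $S$, the chain contains the following sets.
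\begin{enumerate}
\item[(a)] For each selected light block $[t_a,t_{a+1}]$, the set $\{y\le t_a\}$. This is the only set lying in the block.
\item[(b)] For each $j$ such that $I_j$ and $I_{j+3}$ are selected, one set $X$ lying in $I_{j+1}\cup I_{j+2}$ with $\delta_S(X)\le K\omega$.
\end{enumerate}
These sets lie in intervals with disjoint interiors, so they are strictly nested in the order of their intervals. Every member $X$ of the chain has $\delta_S(X)\le K\omega$. This gives the bound on $D$.

Let $\rho(t)$ be the total weight of the split edges $e$ with $\min_{v\in e}y(v)\le t<\max_{v\in e}y(v)$. For a block $I$ let $R_I=\int_I\rho(t)\,dt$. An edge $e$ is counted for a range of $t$ of length at most $d(e)$, so
\begin{equation}\label{eq:RI}
\sum_I R_I\le R .
\end{equation}

\medskip
\noindent\textbf{A selected light block.}
Let $I=[t_a,t_{a+1}]$ be such a block, and let $|I|$ be its length. The set $\{y\le t_a\}$ contains $A$ and avoids $B$, so the edges it cuts have weight at least $\omega$. These edges are split, because the set is in the chain. Hence $\rho\ge\omega$ in the interior of $I$, and
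\begin{equation}\label{eq:light}
KR_I\ge K\omega|I|\ge K\omega\,\varphi(|I|/3,\,0).
\end{equation}

\medskip
\noindent\textbf{A selected heavy block.}
Let $I=[s,s']$ be such a block, and let $\lambda=|I|/3$. Let $X$ be the last member of the chain that comes from an interval to the left of $I$, or $\emptyset$ if there is none. Let $X'$ be the first member that comes from an interval to the right of $I$, or $S$ if there is none. Then $S_I=X'\setminus X$ is a part, and
\[
X\subseteq\{y<s\},\qquad \{y\le s'\}\subseteq X'.
\]
Different selected heavy blocks have different parts, because a set of type (b) comes between them. We give $S_I$ the pair
\[
A_I=S_I\cap\{y\le s+\lambda\},\qquad B_I=S_I\cap\{y\ge s'-\lambda\}.
\]
Both sets are non-empty, since $y$ takes the values $s$ and $s'$. Also $d(A_I,B_I)\ge\lambda$. Let $\Gamma_I$ be the credit of this pair, and let $Y\subseteq S_I$ attain $\kappa_I=\kappa_{S_I}(A_I,B_I)$.

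Put $Z=Y\cup\{y\le s+\lambda\}$. Then
\[
Z\cap S_I=Y
\qquad\text{and}\qquad
\{y\le s+\lambda\}\subseteq Z\subseteq\{y<s'-\lambda\}.
\]
So $Z$ lies in the heavy interval $I$, and $\delta_S(Z)>K\omega$. The edges cut by $Z$ that are contained in $S_I$ have total weight $\kappa_I$. Let $F$ be the set of the other edges cut by $Z$, and let $w(F)$ be its weight. Then $\kappa_I+w(F)>K\omega$.

An edge $e\in F$ has an element $u\in Z$, an element $v\notin Z$, and an element $z\notin S_I$. Note that $y(u)<s'-\lambda$ and $y(v)>s+\lambda$. There are two cases.
\begin{itemize}
\item If $z\in X$, then $y(z)<s$ and $v\notin X$. So $e$ is split, and it is counted in $\rho(t)$ for $s\le t\le s+\lambda$.
\item If $z\notin X'$, then $y(z)>s'$ and $u\in X'$. So $e$ is split, and it is counted in $\rho(t)$ for $s'-\lambda\le t\le s'$.
\end{itemize}
It follows that $R_I\ge\lambda\, w(F)\ge w(F)\,\varphi(\lambda,g(S_I))$. Since also $\Gamma_I\ge\kappa_I\,\varphi(\lambda,g(S_I))$, we obtain
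\begin{equation}\label{eq:heavy}
KR_I+\Gamma_I\ge K\omega\,\varphi\bigl(|I|/3,\,g(S_I)\bigr).
\end{equation}

\medskip
\noindent\textbf{Summing.}
Give every other part the pair $(\emptyset,\emptyset)$. Add \eqref{eq:light} and \eqref{eq:heavy} over the selected blocks. The numbers $|I|/3$ sum to at least $\ell/9$, and the numbers $g(S_I)$ sum to at most $g(S)$. By \eqref{eq:RI} and \eqref{eq:phi},
\[
KR+\sum_i\Gamma_i\ \ge\ K\omega\,\varphi\bigl(\ell/9,\,g(S)\bigr)\ \ge\ \frac{K}{81}\,\omega\,\varphi\bigl(\ell,g(S)\bigr)=2\Gamma .\qedhere
\]
\end{proof}

We can afford the price of a sweep only if $d(A,B)$ is at least a constant times $g(S)/\alpha$. The next lemma deals with shorter distances. It is the only place where separability is used.

\begin{lemma}[Bisection]\label{lem:bisect}
Let $m=g(S)\ge2$, and let $(A^\circ,B^\circ)$ be a separated pair for $S\cap P$. Let $(A,B)$ be a pair in $S$ with credit $\Gamma\ge\Gamma_S(A^\circ,B^\circ)$. Suppose that $\Gamma=0$ or $d(A,B)<\sqrt\beta\,m/(4\alpha)$. Then in polynomial time we can find a chain with two parts, and pairs in them with credits $\Gamma_1$ and $\Gamma_2$, such that
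\[
D\le2\alpha\Gamma
\qquad\text{and}\qquad
\Gamma_1+\Gamma_2\ge(1+\beta/2)\,\Gamma .
\]
\end{lemma}

\begin{proof}
Let $X$ attain $\kappa^\circ=\kappa_S(A^\circ,B^\circ)$. The parts are $S_1=X$ and $S_2=S\setminus X$, and the pair in $S_i$ is $(A\cap S_i,B\cap S_i)$. Each part has at least $\beta m$ marked elements, so $g(S_i)\le(1-\beta)m$. The price is $D=\kappa^\circ m$. Since $d(A^\circ,B^\circ)\ge m/\alpha$,
\begin{equation}\label{eq:cheap}
\Gamma\ge\Gamma_S(A^\circ,B^\circ)\ge\kappa^\circ\varphi(m/\alpha,m)=\frac{\kappa^\circ m}{2\alpha}.
\end{equation}
This proves the first inequality. The second is trivial if $\Gamma=0$, so assume $\Gamma>0$.

Let $\omega=\kappa_S(A,B)$, $\ell=d(A,B)$ and $\xi=\alpha\ell/m$. Then $\xi<\sqrt\beta/4\le1/4$ and
\begin{equation}\label{eq:xi}
\Gamma=\frac{\omega m}{\alpha}\cdot\frac{\xi^2}{1+\xi}.
\end{equation}
Comparing this with \eqref{eq:cheap} gives $\kappa^\circ\le2\omega\xi^2\le\beta\omega/8$.

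Let $Y_i\subseteq S_i$ attain $\kappa_i=\kappa_{S_i}(A\cap S_i,B\cap S_i)$. The set $Y_1\cup Y_2$ contains $A$ and avoids $B$, and the edges it cuts have weight at most $\kappa_1+\kappa_2+\kappa^\circ$. Hence
\[
\kappa_1+\kappa_2\ge\omega-\kappa^\circ\ge(1-\beta/8)\,\omega .
\]
If $\kappa_i>0$, then both sets of the pair in $S_i$ are non-empty, and they are at distance at least $\ell$. So in all cases $\Gamma_i\ge\kappa_i\,\varphi(\ell,(1-\beta)m)$. Moreover,
\[
\frac{\varphi(\ell,(1-\beta)m)}{\varphi(\ell,m)}=\frac{1+\xi}{1+\xi-\beta}\ge1+\frac{\beta}{1+\xi}\ge1+\frac{4\beta}{5}.
\]
Therefore $\Gamma_1+\Gamma_2\ge(1-\beta/8)(1+4\beta/5)\,\Gamma\ge(1+\beta/2)\,\Gamma$.
\end{proof}

\subsection{Proof of Main Result}
\label{sec:proof}

The procedure $\texttt{Order}(S,A,B)$ takes a set $S$ and a pair $(A,B)$ in $S$, and returns a permutation of $S$. The algorithm is the call $\texttt{Order}(V,\emptyset,\emptyset)$.

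\medskip
\noindent\textbf{Procedure} $\texttt{Order}(S,A,B)$\textbf{:}
\begin{enumerate}
\item If $g(S)\le1$, return a permutation of $S$ in which the marked element, if there is one, comes last.
\item Obtain a separated pair $(A^\circ,B^\circ)$ for $S\cap P$. If it has more credit than $(A,B)$, replace $(A,B)$ by it.
\item If $\Gamma_S(A,B)>0$ and $d(A,B)\ge\sqrt\beta\,g(S)/(4\alpha)$, divide $S$ by Lemma~\ref{lem:sweep}. Otherwise divide it by Lemma~\ref{lem:bisect}.
\item Call $\texttt{Order}$ on each part with its pair, and concatenate the results in the order of the chain.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first bound the number of calls. At most $|V|-1$ calls produce a non-trivial chain, so fewer than $2|V|$ different sets $S$ occur. A bisection is never trivial. If a sweep is trivial, then $R=0$, so by Lemma~\ref{lem:sweep} the next call on $S$ receives at least twice the credit. Step 2 never lowers the credit. A positive credit is at least $w_{\min}\varphi(d_{\min},n)$, where $w_{\min}$ and $d_{\min}$ are the smallest positive weight and distance. By Lemma~\ref{lem:credit}, it is at most $W(V)$. So the number of calls on any one set is polynomial in the length of the input, and the algorithm runs in polynomial time.

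Let $c=40K/\beta$. We show by induction on the recursion that the permutation $\pi$ returned by $\texttt{Order}(S,A,B)$ satisfies
\begin{equation}\label{eq:claim}
C_S(\pi)\le c\alpha\bigl(K\,W(S)-\Gamma_S(A,B)\bigr).
\end{equation}
If the call stops in Step 1, then every span is zero, and the right-hand side is non-negative by Lemma~\ref{lem:credit}.

Otherwise, a replacement in Step 2 only makes \eqref{eq:claim} stronger. So we may let $(A,B)$ be the pair held after Step 2, and let $\Gamma$ be its credit. We claim that the chain chosen in Step 3 satisfies
\begin{equation}\label{eq:step}
D\le c\alpha\Bigl(KR+\sum_i\Gamma_i-\Gamma\Bigr).
\end{equation}

Suppose the step is a sweep. Let $m=g(S)$, $\omega=\kappa_S(A,B)$ and $\xi=\alpha\,d(A,B)/m$. The function $\xi^2/(1+\xi)$ is increasing and $\xi\ge\sqrt\beta/4$, so
\[
\frac{\xi^2}{1+\xi}\ge\frac{\beta/16}{5/4}=\frac{\beta}{20}.
\]
The identity \eqref{eq:xi} now gives $\omega m\le20\alpha\Gamma/\beta$. By Lemma~\ref{lem:sweep}, we have $D\le2K\omega m\le c\alpha\Gamma$, and the bracket in \eqref{eq:step} is at least $\Gamma$. So \eqref{eq:step} holds.

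Suppose the step is a bisection. The hypotheses of Lemma~\ref{lem:bisect} hold by Steps 2 and 3. So $D\le2\alpha\Gamma$, and the bracket in \eqref{eq:step} is at least $\beta\Gamma/2$. Since $c\ge4/\beta$, again \eqref{eq:step} holds.

By Lemma~\ref{lem:concat}, the induction hypothesis, \eqref{eq:volume} and \eqref{eq:step},
\begin{align*}
C_S(\pi)&\le D+c\alpha\sum_i\bigl(K\,W(S_i)-\Gamma_i\bigr)\\
&=c\alpha K\,W(S)+D-c\alpha\Bigl(KR+\sum_i\Gamma_i\Bigr)\\
&\le c\alpha\bigl(K\,W(S)-\Gamma\bigr).
\end{align*}
This proves \eqref{eq:claim}. Taking $S=V$ gives the theorem with $c_0=40K^2$.
\end{proof}

\section{Special Cases of MSCO}
\label{sec:special}

To use Theorem~\ref{thm:main}, we need a separable metric whose volume is at most the optimal cost. We recall the known relaxations in Subsection~\ref{sec:relax}. In Subsections~\ref{sec:general} and~\ref{sec:minor} we check that they give such metrics. These checks are standard, and we include them for completeness.

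\subsection{Spreading Metrics}
\label{sec:relax}

MLA is NP-hard \citep{GJS76}, and under the Small-Set Expansion Hypothesis it has no constant-factor approximation in general graphs \citep{RST12}. Recursive use of balanced cuts gives the ratio $O(\log^2n)$ \citep{LR99}. \cite{ENRS00} introduced spreading metrics and obtained $O(\log n\log\log n)$. Working with the same linear program, \cite{RR04} obtained $O(\log n)$ in general, and $O(\log\log n)$ for planar graphs and graphs with an excluded minor.

For MSCO, the linear program has variables $d(u,v)$ and $x_e$:
\begin{alignat*}{3}
\text{(LP)}\qquad&\text{minimize}\quad&&\sum_{e\in E}w_ex_e\\
&\text{subject to}\quad&&d\text{ is a metric on }V,\\
&&&x_e\ge d(u,v)&\qquad&\text{for }u,v\in e\in E,\\
&&&\sum_{v\in U}d(u,v)\ge\frac{|U|^2-1}{4}&&\text{for }u\in U\subseteq P.
\end{alignat*}
\cite{CHKR10} and \cite{FL07} added the requirement that $d$ be of \emph{negative type}. This means that $d(u,v)=\|z_u-z_v\|^2$ for some vectors $z_v$. We call the resulting semidefinite program (SDP).

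Both programs are relaxations. Given a permutation, let $z_v$ be the indicator vector of the marked elements that come strictly before $v$. The resulting $d$ is the metric of points on a line, the marked elements sit at distinct integers, and $d(e)$ is the span of $e$. So $d$ and $x_e=d(e)$ are feasible, and their value is the cost of the permutation.

The last family of constraints can be checked by considering, for each $u$ and each size of $U$, the marked elements nearest to $u$. So the ellipsoid method solves (LP) exactly. It also finds a feasible rational solution of (SDP) within any prescribed additive error. Every positive value of \eqref{eq:obj} is at least the smallest positive weight, so this error can be made negligible, and we ignore it.

Every feasible solution has $W(V)\le\sum_ew_ex_e$. Suppose that $s\ge2$ marked elements are all within distance $r$ of one of them. Then $(s^2-1)/4\le(s-1)r$, and so
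\begin{equation}\label{eq:ball}
s\le4r-1 .
\end{equation}
In particular, distinct marked elements are at distance at least $3/4$.

\subsection{Minimum Linear Arrangement}
\label{sec:general}

We use the structure theorem of \cite{ARV09} in the following form; see also \cite{Lee05}.

\begin{theorem}[Arora, Rao and Vazirani]\label{thm:arv}
For every $\gamma>0$ there are $b,b'>0$ with the following property. Let $d$ be a metric of negative type on $N\ge2$ points, with diameter at most $1$ and average distance at least $\gamma$. Then there are sets $A$ and $B$, each of at least $b'N$ points, with $d(A,B)\ge b/\sqrt{\log N}$. A randomized algorithm finds them in expected polynomial time.
\end{theorem}

\begin{theorem}\label{thm:general}
MSCO has a randomized polynomial time $O(\sqrt{\log n})$-approximation algorithm.
\end{theorem}

\begin{proof}
Let $d$ solve (SDP). By Theorem~\ref{thm:main}, it is enough to find separated pairs with $\alpha=O(\sqrt{\log n})$ and constant $\beta$. Let $U\subseteq P$ and $m=|U|$. If $m=2$, take the two singletons.

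Suppose $m\ge3$. Let $r$ be the least radius for which some $u\in U$ has at least $m/2$ elements of $U$ within distance $r$. By \eqref{eq:ball}, $r>m/8$. Let $U'$ be the set of elements of $U$ within distance $2r$ of $u$.

If $|U'|\le3m/4$, let $A$ be the set of elements of $U$ within distance $r$ of $u$, and let $B=U\setminus U'$. Both sets have at least $m/4$ elements, and $d(A,B)>r>m/8$.

Otherwise $|U'|>3m/4$. By the choice of $r$, each $v\in U'$ has fewer than $m/2$ elements of $U$ at distance less than $r$. So more than a quarter of $U'$ is at distance at least $r$ from $v$. Thus $U'$ has diameter at most $4r$ and average distance at least $r/4$. Apply Theorem~\ref{thm:arv} to $U'$, with the metric $d/(4r)$ and $\gamma=1/16$. This gives two sets of at least $3b'm/4$ elements each, at distance at least
\[
\frac{4rb}{\sqrt{\log m}}\ge\frac{b\,m}{2\sqrt{\log n}} .\qedhere
\]
\end{proof}

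This proves part (i) of Theorem~\ref{thm:apps} for MLA, and the same bound for its extension to hypergraphs.

\subsection{Planar Graphs and Excluded Minors}
\label{sec:minor}

Consider the shortest path metric of a connected graph with non-negative edge lengths. It has \emph{padding parameter} $\tau\ge1$ if, for every $\Delta>0$, there is a random partition of the vertices with two properties. First, every class has diameter at most $\Delta$. Second, each vertex $v$ is \emph{padded} with probability at least $1/2$, meaning that its class contains every vertex within distance $\Delta/\tau$ of $v$.

The study of such partitions for graphs with an excluded minor goes back to \cite{KPR93}. We use two later bounds for graphs with no $K_h$ minor, both valid for all edge lengths. \cite{AGGNT19} obtain $\tau=O(h)$ with a partition that can be sampled in polynomial time. \cite{CF25} show that one can take $\tau=O(\log h)$.

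The \emph{incidence graph} of $H$ is the bipartite graph that joins each $e\in E$ to its elements.

\begin{theorem}\label{thm:minor}
Suppose the incidence graph of $H$ has no $K_h$ minor, where $h\ge3$. Then MSCO has a randomized polynomial time $O(h)$-approximation algorithm. Moreover, the optimal cost is at most $O(\log h)$ times the value of (LP).
\end{theorem}

\begin{proof}
Restricting a permutation to a connected component does not increase any span in that component. A solution of (LP) also restricts to a solution for each component. So we may treat the components separately, and assume that $H$ is connected.

Let $(d,x)$ solve (LP). In the incidence graph, give length $x_e/2$ to every edge incident to the node $e$. Let $d'$ be the resulting shortest path metric on $V$. Then $d'\ge d$ by the triangle inequality, and $d'(e)\le x_e$. So $(d',x)$ is also an optimal solution, and it satisfies \eqref{eq:ball}.

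We show that if the padding parameter is $\tau$, then $d'$ is $(32\tau,1/16)$-separable. Let $U\subseteq P$ and $m=|U|\ge2$. If $m\le16$, any two distinct singletons form a separated pair.

If $m>16$, sample a partition with $\Delta=m/32$. By \eqref{eq:ball}, each class contains at most $m/8$ elements of $U$. The expected number of padded elements of $U$ is at least $m/2$. So with probability at least $1/3$ there are at least $m/4$ of them, and we repeat the sampling until this happens.

Go through the classes one at a time, putting their padded elements of $U$ into $A$, until $|A|\ge m/16$. At this point $|A|<3m/16$. Let $B$ consist of the remaining padded elements of $U$, so that $|B|>m/16$. Padded elements of different classes are more than $\Delta/\tau=m/(32\tau)$ apart. Hence $(A,B)$ is a separated pair.

Both statements now follow from Theorem~\ref{thm:main} and the two bounds on $\tau$.
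\end{proof}

If $H$ is a graph, its incidence graph is obtained by subdividing every edge, and this does not create a $K_h$ minor. So Theorem~\ref{thm:minor} gives part (ii) of Theorem~\ref{thm:apps} for MLA.

\cite{RR04} observed that (LP) has integrality gap $\Omega(\log n)$ on expanders of bounded degree. An expander with fewer than $h$ vertices has no $K_h$ minor, so the second bound of Theorem~\ref{thm:minor} is tight.

\begin{corollary}
For MLA on graphs with no $K_h$ minor, the worst-case integrality gap of (LP) is $\Theta(\log h)$. On planar graphs it is bounded by a constant.
\end{corollary}

\section{Minimum Containing Interval Graph}
\label{sec:interval}

In Minimum Containing Interval Graph, we are given a graph $G=(N,F)$ with $n$ vertices. We seek an interval graph on $N$ that contains $G$ and has as few edges as possible. \cite{RAK91} gave the first polylogarithmic approximation. Later ratios followed those for MLA: \cite{RR04} obtained $O(\log n)$ in general and $O(\log\log n)$ for planar graphs, and \cite{CHKR10} obtained $O(\sqrt{\log n}\log\log n)$.

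We reduce the problem to MSCO. Assume that $G$ has no isolated vertices. Let $M$ be the optimal number of edges, so that $n\le2M$. Take $V=N\cup F$ and $P=N$. For each $v\in N$, create a hyperedge $e_v$ of weight $1$, consisting of $v$ and the edges of $G$ incident to $v$.

\begin{lemma}\label{lem:interval}
This instance of MSCO has optimal cost at most $3M$. From any permutation $\pi$ of $V$, we can construct an interval graph that contains $G$ and has at most $4C(\pi)+4M$ edges.
\end{lemma}

\begin{proof}
Represent an optimal interval graph by closed intervals $J_v$ whose $2n$ endpoints are distinct. Place each $v\in N$ at the left endpoint of $J_v$. Place each edge $uv\in F$ at a point of $J_u\cap J_v$, with all these points distinct. Order $V$ from left to right. Every element of $e_v$ lies in $J_v$, so the span of $e_v$ is at most the number of left endpoints in $J_v$. For two intersecting intervals, exactly one contains the left endpoint of the other. So the spans sum to at most $M+n\le3M$.

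Conversely, given $\pi$, let $J_v$ be the smallest interval of positions that contains $e_v$. If $uv\in F$, then $J_u$ and $J_v$ both contain the position of $uv$. So the interval graph of the $J_v$ contains $G$.

Let $s_v=\spn_\pi(e_v)$. The interval $J_v$ contains at most $s_v$ marked elements other than $v$. Suppose $J_u$ meets $J_v$ and $s_u\le s_v$. Every marked element strictly between $u$ and $v$ lies in $J_u\cup J_v$, so there are at most $2s_v$ of them. For a given $v$, this leaves at most $2(2s_v+1)$ choices of $u$. The number of edges is therefore at most $4C(\pi)+2n\le4C(\pi)+4M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:apps}]
The statements on MLA were proved in Section~\ref{sec:special}. By Lemma~\ref{lem:interval}, a ratio of $\theta$ for the instance above gives a ratio of $12\theta+4$ for Minimum Containing Interval Graph. The instance has $n$ marked elements, so part (i) follows from Theorem~\ref{thm:general}.

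The incidence graph of the instance is obtained from $G$ by subdividing every edge and attaching a leaf to every original vertex. For $h\ge3$, it has no $K_h$ minor if $G$ has none. So part (ii) follows from Theorem~\ref{thm:minor}.
\end{proof}

\section{Future Work}
\label{sec:future}

Our results do not cover directed cuts or precedence constraints. The main example is the scheduling problem of minimizing the storage-time product \citep{RAK91}, for which the best ratio we know of remains $O(\sqrt{\log n}\log\log n)$ \citep{CHKR10}. The difficulty lies in Lemma~\ref{lem:bisect}. A directed cut may be light in the direction that is paid for and heavy in the other direction, and it can then destroy the credit.

It would also be interesting to dispense with the metric. Does every $\alpha$-approximation for Sparsest Cut give an $O(\alpha)$-approximation for MLA? A positive answer would be the exact analogue, for cut costs, of the theorem of \cite{HHL20}.

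Finally, the constant for planar graphs is far too large for practical use. We do not know whether planar MLA has a small constant ratio, or even a polynomial time approximation scheme.

\end{document}
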